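\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{remark}{Remark}
\newcommand{\eps}{\epsilon}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cO}{{\cal O}}
\newcommand{\tO}{\tilde{O}}

\begin{document}
\title{Ultra-Sparse Approximate Distance Preservers,\\ Near-Additive Spanners and Minors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Elkin and Neiman \cite{EN19} constructed multiplicative spanners with $n+o(n)$ edges, and near-additive emulators with $O(n)$ edges. Turning an emulator into an equally sparse subgraph is difficult, because $p$ shortest paths may cross so often that they create $\Theta(p^2)$ independent cycles. We show that stretch $1+\eps$ eliminates this quadratic loss in every weighted undirected graph. For any $p$ pairs of vertices, a spanning tree together with
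$p\cdot(\log p)^{O(\log(1/\eps))}$
further edges preserves all $p$ distances up to a factor of $1+\eps$. The number of further edges depends neither on the size of the graph nor on its weights. For constant $\eps$ it is optimal up to a polylogarithmic factor.

The construction gives {\em ultra-sparse near-additive spanners}. For constant $\eps>0$, every unweighted $n$-vertex graph has a $(1+\eps,\mathrm{polylog}\,n)$-spanner with $n+o(n)$ edges. To our knowledge, even $O(n)$ edges were not known to suffice for additive term $n^{o(1)}$.

It also nearly determines the size of distance-approximating minors of general graphs. For constant $\eps$, the distances among $\sigma$ terminals are preserved up to $1+\eps$ by a minor of size $\tO(\sigma^2)$. The previous upper bound was $O(\sigma^4)$, and $\Omega(\sigma^2)$ is necessary.
\end{abstract}

\section{Introduction}

\subsection{Setting and Definitions}

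Let $G=(V,E)$ be a connected undirected graph with $n$ vertices and positive edge weights, and let $d_G$ be its distance function. A subgraph $H$ is a {\em $(1+\eps)$-preserver} for a set of vertex pairs if $d_H(x,y)\le(1+\eps)d_G(x,y)$ for each pair $x,y$ of the set. When $G$ is unweighted, $H$ is a {\em $(1+\eps,\beta)$-spanner}, or a {\em near-additive spanner}, if $d_H(x,y)\le(1+\eps)d_G(x,y)+\beta$ for all $x,y\in V$. An {\em emulator} need not be a subgraph: it may join any two vertices by a virtual edge whose weight is their distance. A graph with $n+o(n)$ edges is {\em ultra-sparse}.

At this level of sparsity, the informative measure of size is the number of edges beyond a spanning forest. The {\em excess}, or cycle rank, of a graph $H$ with $c$ connected components is
\[
\ex(H)=|E(H)|-|V(H)|+c~.
\]
Subdividing an edge does not change the excess, and deleting an edge does not increase it. Every subgraph $H$ of $G$ extends to a connected spanning subgraph with $n-1+\ex(H)$ edges. Logarithms are binary, and $\tO(f)$ means $f\cdot(\log f)^{O(1)}$.

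\subsection{Prior Work and Our Results}

If ties are broken consistently, two shortest paths meet in at most one common subpath. Hence $p$ distances can be preserved exactly with excess at most $\binom p2$. This observation underlies the distance preservers of Coppersmith and Elkin \cite{CE06}, and $p$ pairwise crossing segments in the plane show that the quadratic bound is tight for exact distances.

For stretch $1+\eps$, Kogan and Parter \cite{KP22} obtained preservers with $(n+p)\cdot n^{o(1)}$ edges, and sharper tradeoffs appear in \cite{ES23,NS24}. These bounds contain a term that is superlinear in $n$. We are not aware of an earlier bound of the form $p^{1+o(1)}$ on the excess in general graphs, for any constant stretch.

Our main result (Theorem \ref{thm:main}) is that any $p$ pairs in any weighted graph have a $(1+\eps)$-preserver $H$ with
\[
\ex(H)\le p\cdot(\log p)^{O(\log(1/\eps))}~.
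\]
For constant $\eps$ this is $\tO(p)$, while $\Omega(p\log p)$ can be necessary (Claim \ref{cl:lb}). In other words, any $p$ virtual edges can be simulated inside the graph, almost without loss of accuracy, by one spanning tree and $\tO(p)$ more edges.

\subsection{Near-Additive Spanners}

Near-additive spanners were introduced by Elkin and Peleg \cite{EP04}. The sparsest ones known to us with $\beta=n^{o(1)}$ are due to Pettie \cite{Pet09}. They have $O(n\log\log(\eps^{-1}\log\log n))$ edges and $\beta=O(\eps^{-1}\log\log n)^{\log\log n}$. Elkin and Neiman \cite{EN19} reached size $O(n)$ with essentially the same $\beta$, but only for emulators. They also gave efficient constructions of ultra-sparse subgraphs, but with multiplicative stretch $\omega(\log n)$. Elkin and Matar \cite{EM21} later made the emulators ultra-sparse.

We obtain both kinds of guarantee in one ultra-sparse subgraph (Theorem \ref{thm:spanner}). For every $t\ge1$, every unweighted graph has a subgraph with at most $n-1+n/t$ edges that has multiplicative stretch $O(t\log n)$ and is also a $(1+\eps,\beta)$-spanner with
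\[
\beta=t\cdot(\log n)^{O(\log(1/\eps))}~.
\]
For $t\le n^{1-\Omega(1)}$, subdivisions of graphs of large girth force both the stretch and $\beta$ to be $\Omega(t\log n)$. So for constant $\eps$ the tradeoff is optimal up to a polylogarithmic factor in $\beta$.

Our constructions are deterministic and take polynomial time. Unlike \cite{EN19}, we give no near-linear time or distributed implementation. We also do not optimize the constant in the exponent, so for very small $\eps$ our $\beta$ is polynomially larger than that of the denser spanners above.

\subsection{Distance-Approximating Minors}

Let $S\subseteq V$ be a set of $\sigma$ terminals. An {\em $\alpha$-approximating minor} is a weighted minor $G'$ of $G$ that retains the terminals as distinct vertices and satisfies $d_G\le d_{G'}\le\alpha\cdot d_G$ on $S\times S$. Krauthgamer, Nguyen and Zondiner \cite{KNZ14} showed that $O(\sigma^4)$ vertices suffice for $\alpha=1$. Cheung, Goranci and Henzinger \cite{CGH16} obtained $O(\sigma^{2+2/k})$ vertices for $\alpha=2k-1$, and proved that $\Omega(\sigma^2)$ vertices can be necessary for every fixed $\alpha<2$.

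Both upper bounds overlay a collection of shortest paths, and pay the square of their number. For planar graphs, Chang, Krauthgamer and Tan \cite{CKT22} avoided the squaring by using planar emulators in place of minors. Chang and Conroy \cite{CC25} then constructed $(1+\eps)$-approximating minors of near-linear size for planar and minor-free graphs, using shortest-path separators.

Our theorem removes the squaring in all graphs. For constant $\eps$ and every integer $k\ge1$ we obtain $(2k-1)(1+\eps)$-approximating minors with $\tO(\sigma^{1+1/k})$ vertices and edges (Corollary \ref{cor:minor}). In particular, for every fixed $1<\alpha<2$ the worst-case size is $\sigma^2$, up to polylogarithmic factors.

\subsection{Technical Overview}

We identify two kinds of requirements, called {\em tasks}, that can be met while creating few cycles with whatever has already been built. The first is to preserve a family of shortest paths of which only a few visit any ball. The second is to connect each vertex of a set $X$ to {\em some} nearby vertex of a set $A$. A shortest-path forest would meet the second requirement, but its branches may cross the existing paths very often. So we follow a branch only until it meets an existing path that is already well connected to $A$. A doubling argument selects the stopping point so that half of the crossings improve the connection of the path that is crossed. Each short piece of an existing path can be improved only logarithmically many times.

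It remains to express arbitrary distances by such tasks. Suppose that every ball meets at most $Q$ paths of a family. We pick well-separated hubs in the crowded places, and reroute each path through two hubs. The new paths between the hubs are not inserted. Instead they return to the family, which at a smaller scale now has at most $Q^{5/6}$ paths per ball. After $O(\log\log Q)$ rounds the family is itself a task. This process multiplies the number of paths by at most $Q$. We therefore precede it with a step which ensures that a family with parameter $Q$ is small enough to absorb that factor.

Several ingredients are adapted from earlier work. Routing through hubs near the first and last crowded points of a path, with doubly exponential density thresholds, is the method of \cite{EP04,TZ06,EN19}. The exponent $4/3$ in our thresholds appears in \cite{Pet09} for a similar counting reason. Tan and Zhang \cite{TZ23} pass paths down to smaller balls recursively in their sublinear additive spanners. Our stopping rule is a form of path buying \cite{BKMP10}, and is close in spirit to the logarithmic-error arguments of \cite{CGK13,BCF23}. The dependence on the weights is removed by counting components across scales, as in \cite{KS97}.

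\subsection{Related Work}

Very sparse spanners cannot have a purely additive error of $n^{o(1)}$ \cite{AB17}, and lower bounds on $\beta$ in terms of $\eps$ are proved in \cite{ABP18}. Near-additive spanners and their relation to hopsets are surveyed in \cite{EN20}; see also \cite{AFG26}. Deterministic distributed constructions of ultra-sparse multiplicative spanners appear in \cite{BEG22}. Recent work treats spanners for short distances \cite{CL26}, and exact preservers and pairwise additive spanners \cite{CCTY26}. If distortion $O(\log\sigma)$ is acceptable, a minor needs no non-terminal vertices at all \cite{Fil19}.

\subsection{Organization}

Section \ref{sec:tasks} defines tasks and fulfills them with small excess. Section \ref{sec:reduce} reduces the preservation of distances to tasks and proves the main theorem. Spanners and minors are derived in Section \ref{sec:appl}.

\section{Laying Paths with Few Cycles}\label{sec:tasks}

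Until Section \ref{sec:main} the graph $G$ is unweighted, $d=d_G$, and balls are closed balls of $G$. Subgraphs are understood to contain all of $V$, possibly as isolated vertices. We break ties by adding to the $i$th edge an infinitesimal length proportional to $2^{-i}$, and call the resulting unique shortest paths {\em geodesics}. A subpath of a geodesic is a geodesic, so two geodesics that meet intersect in a common subpath. The {\em error} of a subgraph $H$ on a geodesic with endpoints $x,y$ is $d_H(x,y)-d(x,y)$.

A {\em scale} is a power of 2. All lemmas will be applied to finely subdivided graphs. We may thus assume that the scales are large enough for every length at which we cut a path to be an integer.

An {\em $(r,Q)$-family} is a family of geodesics of length at most $r$, with repetitions allowed, such that every ball of radius $8r$ meets at most $Q$ of them. Fix parameters $q\ge1$ and $0<\eta\le1/2$. There are two kinds of {\em tasks} of scale $r$.
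\begin{itemize}
\item A {\em thin task} is an $(r,q)$-family $\cF$. Its size is $|\cF|$. A subgraph {\em fulfills} it if its error on every member of $\cF$ is at most $\eta r$.
\item A {\em gathering task} is a pair of sets $A\subseteq X\subseteq V$ with $d(x,A)\le r$ for all $x\in X$. Its size is $|X|$. A subgraph $H$ {\em fulfills} it if $d_H(x,A)\le2r$ for all $x\in X$.
\end{itemize}

Consider a collection of tasks of total size at most $M$, where $M\ge2$, with at most $w$ tasks of each scale. Let $h$ and $\Gamma$ be the least powers of 2 such that
\[
h\ge\max\{64,\,8\log M\}\qquad\text{and}\qquad \Gamma\ge 4M^5h/\eta~,
\]
and put $g=h/4$. Since $2^{h/8}\ge 4h$ and $2^{h/8}\ge M$, we have $2^{g-1}>Mh$.

\paragraph{Construction.}
We process the tasks in nondecreasing order of scale, and {\em lay} directed geodesics one at a time. Geodesics of length zero are ignored. Let $K$ denote the union of the geodesics laid so far. A task of scale $r$ and size $m$ will lay at most $m$ geodesics, each of length at most $r$. Each of them is cut into at most $h$ {\em pieces} of length at most $u=r/h$.

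While a task of scale $r$ is processed, a geodesic is {\em old} if it was laid at a scale of at most $r/\Gamma$. The {\em obstacles} are
\begin{itemize}
\item the pieces of the laid geodesics that are not old, including those of the current task, and
\item the connected components formed by the old geodesics, which we call {\em old components}.
\end{itemize}
An old component has at most $\mu_r=Mr/\Gamma\le u$ edges. Thus there are at most $Mh$ obstacles, they cover all laid geodesics, and each is a connected subgraph of $K$ with at most $u$ edges. A directed geodesic {\em hits} an obstacle if one of its vertices other than the first lies on that obstacle. Its {\em cost} is the number of obstacles it hits just before it is laid.

For a thin task we lay every member, in an arbitrary direction.

For a gathering task, every obstacle $O$ carries a label $\lambda(O)\in\{1,\dots,g+1\}$. The label is set to $g+1$ at the start of the task, or when $O$ is created. We handle the vertices $x\in X$ in turn. Let $P$ be the geodesic to $x$ from a nearest vertex of $A$. For $0\le j\le g$, let $P_j$ be the suffix of $P$ that starts at the last vertex lying on an obstacle of label at most $j$. If there is no such vertex, let $P_j=P$. Let $\cO_j$ be the set of obstacles hit by $P_j$. Then $\cO_0\supseteq\dots\supseteq\cO_g$, and all labels in $\cO_j$ exceed $j$. Choose $j<g$ with
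\begin{equation}\label{eq:double}
|\cO_j|\le2|\cO_{j+1}|~.
\end{equation}
Such an index exists, as otherwise $|\cO_{g-1}|\ge1$ and $|\cO_0|\ge2^{g-1}>Mh$. Lay $P_j$, and set the label of every member of $\cO_{j+1}$ to $j+1$.

\begin{lemma}\label{lem:task}
At the end of a gathering task of scale $r$, we have $d_K(x,A)\le3r/2$ for all $x\in X$. The total cost of a task of either kind is at most $\max\{q,h\}$ times the number of distinct obstacles that are hit during the task.
\end{lemma}
\begin{proof}
Consider a gathering task. We maintain the invariant that
\[
d_K(v,A)\le d(v,A)+2u\cdot\lambda(O)\qquad\text{whenever }v\in O\text{ and }\lambda(O)\le g~.
\]
Suppose that $P_j$ is laid. Its first vertex $z$ is in $A$ or lies on an obstacle of label at most $j$, so $d_K(z,A)\le d(z,A)+2uj$. Since $P$ is a shortest path from $A$, every vertex $v$ of $P_j$ now satisfies $d_K(v,A)\le d(v,A)+2uj$. In particular, $d_K(x,A)\le r+2ug=3r/2$. If an obstacle contains such a vertex $v$, then each of its vertices $v'$ satisfies
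\[
d_K(v',A)\le u+d(v,A)+2uj\le d(v',A)+2u(j+1)~.
\]
So the new labels respect the invariant.

The cost of $P_j$ is $|\cO_j|$. The labels in $\cO_{j+1}$ were at least $j+2$, so all of them decrease. By \eqref{eq:double}, the cost is at most twice the number of decreases. A label decreases at most $g$ times, and only when its obstacle is hit. Hence the task costs at most $2g\le h$ per obstacle hit.

In a thin task, every obstacle lies in a ball of radius $u\le 8r$, and so is hit at most $q$ times.
\end{proof}

\begin{lemma}\label{lem:cost}
The total cost of all tasks is at most $2\max\{q,h\}\cdot wMh\log\Gamma$.
\end{lemma}
\begin{proof}
For $r=2^i$, $i\in\mathbb{Z}$, let $c_r$ be the number of components formed by the geodesics laid at scales at most $r$. Let $m_r$ be the number of pieces laid at scales in $(r/\Gamma,r]$. Among the components counted by $c_{r/\Gamma}$, let $z_r$ be the number that meet one of these $m_r$ pieces. A task of scale $r$ hits at most $m_r+z_r$ distinct obstacles.

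A component counted by $c_r$ either contains one of the $m_r$ pieces, or is a component counted by $c_{r/\Gamma}$ that meets none of them. Therefore
\[
c_r\le m_r+c_{r/\Gamma}-z_r~.
\]
Sum over all $r$ up to the largest scale. As $\sum_r c_{r/\Gamma}\le\sum_r c_r$, we get $\sum_r z_r\le\sum_r m_r$. There are at most $Mh$ pieces, and each is counted in at most $\log\Gamma$ of the numbers $m_r$. Hence $\sum_r(m_r+z_r)\le2Mh\log\Gamma$. Each scale has at most $w$ tasks, so Lemma \ref{lem:task} completes the proof.
\end{proof}

The cost does not yet bound the excess of $K$, because a geodesic may enter one old component many times. We now delete the resulting short cycles.

\paragraph{Pruning.}
Call a vertex {\em special} if it belongs to the set $X$ of a gathering task, or is an endpoint of a laid geodesic, or is an endpoint of the intersection of two laid geodesics. There are at most $3M+M(M-1)\le2M^2$ special vertices. All laid geodesics through a non-special vertex use the same two edges there. So the special vertices cut $K$ into paths, which we call {\em segments}, and every laid geodesic is a concatenation of segments.

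Order the segments by the time at which they were first laid, following the direction of the geodesic for segments that were first laid together. The scale of a segment is the scale at which it was first laid. We {\em discard} a segment of scale $r$ if its endpoints are connected by earlier segments, discarded or not, each of length at most $\mu_r$. Let $H$ be the union of the segments that are kept.

\begin{lemma}\label{lem:fulfill}
The subgraph $H$ fulfills all the tasks.
\end{lemma}
\begin{proof}
The endpoints of a discarded segment of scale $r$ are connected by {\em kept} segments of length at most $\mu_r$ each. This follows by induction along the order, since earlier segments have scale at most $r$, and $\mu_r$ is increasing in $r$. A simple path has at most $2M^2$ segments, so these endpoints are at distance at most $2M^2\mu_r$ in $H$.

Now take a simple path between special vertices that is present in $K$ at the end of a task of scale $r$. It consists of at most $2M^2$ segments of scale at most $r$. Bypassing the discarded ones lengthens it by at most $4M^4\mu_r\le\eta r\le r/2$. For a thin task, apply this to its members. For a gathering task, apply it to the paths given by Lemma \ref{lem:task}, whose endpoints are special because $A\subseteq X$.
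\end{proof}

\begin{lemma}\label{lem:excess}
The excess of $H$ is at most the total cost.
\end{lemma}
\begin{proof}
Add the kept segments in order. Each raises the excess by at most 1. Suppose that $e$ raises it, and that $e$ was first laid as a part of the geodesic $P$, at scale $r$. The last vertex $y$ of $e$ must lie on an earlier segment. Since $P$ is simple, $y$ lies on a geodesic laid before $P$, and thus on an obstacle $O$ that is hit by $P$.

We claim that $y$ is the first vertex of $P$ on $O$. Suppose instead that this first vertex is $y'\ne y$. If $O$ is a piece, then it is a geodesic, and so it contains the subpath $P[y',y]$. Then the last edge of $e$, and hence all of $e$, was laid before $P$, a contradiction.

If $O$ is an old component, then it is a union of whole laid geodesics, so $y'$ is special. Since $O$ has at most $\mu_r$ edges, the geodesic $P[y',y]$ has length at most $\mu_r$. From the first vertex of $e$ we can walk back along $P$ to $y'$, and then through $O$ to $y$. This walk uses only earlier segments of length at most $\mu_r$, so $e$ was discarded, again a contradiction.

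By the claim, the pair $(P,O)$ determines $e$. The number of such pairs is the total cost.
\end{proof}

Lemmas \ref{lem:cost}--\ref{lem:excess} give the following.

\begin{theorem}\label{thm:tasks}
Every collection of tasks of total size at most $M$, with at most $w$ tasks of each scale, is fulfilled by a subgraph of excess $O\big(M\cdot w\cdot(q+\log M)\cdot\log^2(M/\eta)\big)$.
\end{theorem}

\section{Approximate Preservers of Near-Linear Excess}\label{sec:reduce}

\subsection{Hubs and Links}

Given a multiset $U$ of vertices, called {\em sites}, let $\vol(x,\rho)$ be the number of sites within distance $\rho$ of $x$. The next lemma will be used twice.

\begin{lemma}\label{lem:hubs}
Let $\rho$ be a scale and let $\rho'\ge2s+2R+\rho$, where $s,R>0$. Suppose that all vertices $x$ of a set $X$ satisfy $\vol(x,\rho)\ge\Delta>0$ and $\vol(x,\rho')\le\Delta'$. Let $A$ be a maximal subset of $X$ with pairwise distances greater than $2\rho$. Call its vertices {\em hubs}, and call the geodesics of length at most $R$ between distinct hubs {\em links}. Then:
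\begin{enumerate}
\item[(a)] The pair $A\subseteq X$ is a gathering task of scale $2\rho$.
\item[(b)] There are at most $|U|\Delta'/\Delta^2$ links, and a ball of radius $s$ meets at most $(\Delta'/\Delta)^2$ of them.
\item[(c)] Suppose that $H$ fulfills this task, and that $x,y\in X$ have $d(x,y)\le R-8\rho$. Then there are hubs $a,a'$, equal or joined by a link, with $d_H(x,a)\le4\rho$, $d_H(y,a')\le4\rho$ and $d(a,a')\le d(x,y)+8\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) holds by maximality, and (c) follows from it by the triangle inequality. The balls of radius $\rho$ around the hubs are disjoint. So $|A|\le|U|/\Delta$, and at most $\Delta'/\Delta$ hubs lie within distance $2s+2R$ of a given hub. This bounds the number of links. If a ball of radius $s$ meets a link with endpoint $a$, then every link that meets this ball has both endpoints within distance $2s+2R$ of $a$. This proves (b).
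\end{proof}

\subsection{Thinning a Family of Geodesics}

When we cut a path into {\em parts} of length $r$, the last part may be shorter.

\begin{lemma}\label{lem:step}
Let $L\ge1024$ be a power of 2, let $R$ be a scale, and put $r=R/L$. Let $\cF$ be an $(R,Q)$-family with $Q\ge L^{20}$. There are a gathering task of scale $64r$ and an $(r,Q^{5/6})$-family $\cF'$, each of size at most $2L|\cF|$, with the following property. If $H$ fulfills the task and has error at most $\xi r$ on all members of $\cF'$, where $0\le\xi\le1$, then $H$ has error at most $(\xi+768/L)R$ on all members of $\cF$.
\end{lemma}
\begin{proof}
Cut each member of $\cF$ into at most $L$ parts of length $r$. Each member contributes its cut points and its two endpoints, at most $2L$ vertices in all, to the multiset $U$ of sites. A site $x$ is {\em heavy} if $\vol(x,32r)\ge Q^{2/3}$, and {\em light} otherwise. Every site has $\vol(x,8R)\le2LQ$. Apply Lemma \ref{lem:hubs} to the set $X$ of heavy sites, with links of length at most $2R$ and with
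\[
\rho=32r,\qquad s=8r,\qquad \rho'=8R,\qquad \Delta=Q^{2/3},\qquad \Delta'=2LQ~.
\]
This gives the gathering task. Cut each link into at most $2L$ parts of length $r$. Let $\cF'$ consist of the parts of the links, and of those parts of members of $\cF$ that have a light endpoint.

The links have at most $8L^3Q^{-1/3}|\cF|\le|\cF|$ parts altogether, so $|\cF'|\le2L|\cF|$.

Next, fix a ball of radius $8r$. It meets at most $4L^2Q^{2/3}$ links, and so at most $8L^3Q^{2/3}$ of their parts. Suppose that it meets a part of a member of $\cF$ with a light endpoint $z$. Every part of a member of $\cF$ that meets the ball begins at a site within distance $18r$ of $z$, and distinct parts begin at distinct elements of the multiset $U$. Thus there are fewer than $Q^{2/3}$ such parts. In total the ball meets at most $9L^3Q^{2/3}$ members of $\cF'$. This is at most $Q^{5/6}$, as $Q\ge L^{20}\ge9^6L^{18}$.

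Finally, let $P\in\cF$. If none of the sites contributed by $P$ is heavy, then all its parts are in $\cF'$, and its error is at most $L\xi r=\xi R$. Otherwise, let $x$ and $y$ be the first and the last heavy ones. By Lemma \ref{lem:hubs}(c), we can replace $P[x,y]$ by two paths in $H$ of length at most $128r$ each, and at most one link, of length at most $d(x,y)+256r$. The link has at most 256 more parts than $P[x,y]$. The parts of $P$ outside $P[x,y]$ belong to $\cF'$. So the new route uses at most $L+256$ members of $\cF'$, and the error is at most
\[
512r+(L+256)\xi r\le\xi R+768r~.\qedhere
\]
\end{proof}

We now iterate this step. Given $0<\delta\le1$ and $Q_{\max}\ge4$, put $\ell=\lceil4\log\log Q_{\max}\rceil$, and let $L$ be the least power of 2 that is at least $1536\ell/\delta$. We fix the parameters in the definition of thin tasks to be
\begin{equation}\label{eq:param}
q=L^{20},\qquad\eta=\delta/2~.
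\end{equation}

\begin{lemma}\label{lem:thin}
Let $\cF$ be an $(R,Q)$-family, where $R$ is a scale and $1\le Q\le Q_{\max}$. There are at most $\ell+1$ tasks, of total size at most $Q|\cF|$ and with scales in $[R/Q,R]$, such that every subgraph fulfilling them has error at most $\delta R$ on all members of $\cF$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:step} repeatedly, as long as the second parameter of the current family exceeds $q$. Take the gathering tasks that are produced, and take the last family as a thin task. Let $m$ be the number of steps. The case $m=0$ is immediate.

If $m\ge1$, then $Q^{(5/6)^{m-1}}>L^{20}$. This gives $(6/5)^m\le\log Q$, and so $m\le\ell$. Since $(6/5)^{m-1}\ge m/5$, it also gives $Q>L^{4m}$. Hence the total size is at most $3(2L)^m|\cF|\le Q|\cF|$, and the smallest scale is $R/L^m\ge R/Q$.

On the last family, the error divided by the scale is at most $\eta$. Each step back adds at most $768/L$ to this ratio, so it never exceeds $\eta+768\ell/L\le\delta\le1$.
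\end{proof}

\subsection{Geodesics that Stay Close to a Set of Sites}

Define $\Delta_0=1$ and $\Delta_{i+1}=2\Delta_i^{4/3}$, so that $\log\Delta_i=3((4/3)^i-1)$. Let $b\ge1024$ be a power of 2, let $N\ge2$, and let $\nu$ be an integer with $\Delta_\nu>N$. We use \eqref{eq:param} with $\delta=1/(2b)$ and $Q_{\max}=4N$. Thus
\begin{equation}\label{eq:sizes}
\ell=O(\nu),\qquad q=O(\nu b)^{20},\qquad\eta=1/(4b)~.
\end{equation}
Let $U$ be a set of at most $N$ sites and let $r_0$ be a scale. Put $r_j=r_0b^j$ and $D=r_{2\nu}$.

\paragraph{Construction.}
For $1\le j\le2\nu$ and $0\le i<\nu$, let
\[
X_{j,i}=\{x\in U~:~\vol(x,64r_{j-1})\ge\Delta_i\ \text{ and }\ \vol(x,60r_j)<\Delta_{i+1}\}~.
\]
To each nonempty $X_{j,i}$ apply Lemma \ref{lem:hubs}, with $\rho=64r_{j-1}$, $R=2r_j$, $s=16r_j$, $\rho'=60r_j$, $\Delta=\Delta_i$ and $\Delta'=\Delta_{i+1}$. This yields a gathering task and at most $2|U|\Delta_i^{-2/3}$ links. The links form a $(2r_j,4\Delta_i^{2/3})$-family, and $4\Delta_i^{2/3}\le4N$ because $X_{j,i}$ is nonempty. Apply Lemma \ref{lem:thin} to this family. Let ${\cal T}(U,r_0)$ be the collection of all the tasks obtained.

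\begin{claim}\label{cl:count}
The collection ${\cal T}(U,r_0)$ has $O(\nu^3)$ tasks, of total size at most $18\nu^2|U|$, with scales in $[r_0/N,2D]$.
\end{claim}
\begin{proof}
There are $2\nu^2$ pairs $(j,i)$. Each contributes one gathering task of scale $128r_{j-1}$ and size at most $|U|$. It also contributes at most $\ell+1$ further tasks, with scales in $[2r_j/(4N),2r_j]$ and of total size at most $4\Delta_i^{2/3}\cdot2|U|\Delta_i^{-2/3}=8|U|$.
\end{proof}

\begin{lemma}\label{lem:sites}
Let $H$ fulfill ${\cal T}(U,r_0)$. Let $P$ be a geodesic from $y$ to $z$ of length at most $D$, and suppose that every vertex $v$ of $P$ is assigned a site $\hat v$ with $d(v,\hat v)\le r_0$. Then
\[
d_H(\hat y,\hat z)\le d(y,z)+2054\,D/b~.
\]
\end{lemma}
\begin{proof}
We may assume $y\ne z$. For a subpath $I=P[v,v']$ write $\err(I)=d_H(\hat v,\hat v')-d(v,v')$. This quantity is subadditive under concatenation.

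For $0\le j\le2\nu$, cut $P$ into parts of length $r_j$, starting at $y$, and call them {\em $j$-blocks}. There are at most $D/r_j$ of them. The {\em children} of a $j$-block are the $(j-1)$-blocks that it contains. Blocks with different indices $j$ are regarded as distinct, so the blocks form a tree whose root is the $2\nu$-block $P$.

The {\em level} of a $j$-block with first vertex $v$ is the index $i$ for which $\Delta_i\le\vol(v,62r_j)<\Delta_{i+1}$. It satisfies $0\le i<\nu$. The ball that defines the level of a child is contained in that of its parent, so the level of a child is at most that of its parent.

Suppose that a $j$-block of level $i$ has a child of level $i$. Let $v$ be the first vertex of the first such child, and let $v'$ be the last vertex of the last such child. Each of $\hat v,\hat v'$ is within distance $2r_{j-1}$ of the first vertex of a child of level $i$, and within distance $2r_j$ of the first vertex of the block. Hence $\hat v,\hat v'\in X_{j,i}$. Also,
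\[
d(\hat v,\hat v')\le d(v,v')+2r_0\le2r_j-512r_{j-1}~.
\]
So Lemma \ref{lem:hubs}(c) applies. By Lemma \ref{lem:thin}, the error of $H$ on a link is at most $\delta\cdot2r_j=r_{j-1}$. Therefore
\begin{equation}\label{eq:bridge}
\err(P[v,v'])\le2\cdot256r_{j-1}+512r_{j-1}+2r_0+r_{j-1}\le1027r_{j-1}~.
\end{equation}

Define the {\em offset} of a $j$-block of level $i$ to be $j-i$, and for $j\ge1$ define its {\em charge} to be $1027r_{j-1}$. Fix $\theta\in\{1,\dots,\nu\}$. We claim that if a block $I$ has offset at least $\theta$, then $\err(I)$ is at most the total charge of the blocks of offset exactly $\theta$ in the subtree of $I$.

We use induction on $j$. No 0-block has positive offset, so the base case is vacuous. Let $I$ be a $j$-block of offset at least $\theta$. If all its children have offset at least $\theta$, add up their bounds. Otherwise, $I$ has offset exactly $\theta$, and the children of offset below $\theta$ are precisely those with the same level as $I$. All of them lie in the subpath $P[v,v']$ above, which by \eqref{eq:bridge} is paid for by the charge of $I$. The induction hypothesis applies to every child outside this subpath. This proves the claim.

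The root has offset greater than $\nu$, so the claim bounds $\err(P)$ for each of the $\nu$ values of $\theta$. A block is charged for at most one value. Summing over $\theta$, we get
\[
\nu\cdot\err(P)\le\sum_{j=1}^{2\nu}\frac{D}{r_j}\cdot1027r_{j-1}=\nu\cdot2054\,D/b~.\qedhere
\]
\end{proof}

\subsection{Main Theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $G$ be a connected undirected graph with $n$ vertices and positive edge weights, let $p\ge4$, and let $0<\eps\le1/2$. Every set of at most $p$ vertex pairs has a $(1+\eps)$-preserver of excess at most $p\cdot(\log p)^{O(\log(1/\eps))}$. Consequently, it has a connected spanning $(1+\eps)$-preserver with at most
\[
n-1+p\cdot(\log p)^{O(\log(1/\eps))}
\]
edges. The implied constant is absolute.
\end{theorem}
\begin{proof}
If $\eps\le1/p$, then $(\log p)^{\log(1/\eps)}\ge p$, and a union of consistently chosen shortest paths suffices. So assume $\eps>1/p$.

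Let $b$ be the least power of 2 that is at least $2^{14}/\eps$. Let $\nu$ be the least positive integer with $\Delta_\nu>2pb^{2\nu}$, and put $N=2pb^{2\nu}$. Since $\log b=O(\log p)$ and $\log\Delta_\nu$ grows exponentially in $\nu$, we have
\[
\nu=O(\log\log p),\qquad N=p\cdot(\log p)^{O(\log(1/\eps))},\qquad\log N=O(\log^2p)~.
\]

Multiply all weights by a large number and round them up to integers. Then replace every edge by a path of that many unit edges. If the multiplier is large enough, rounding changes distances by a factor of at most $1+\eps/3$. Our integrality assumption then holds too, because the ratio between the distance of a pair and the smallest length used for it is bounded in terms of $p$ and $\eps$. We work in this unweighted graph.

For a power of two $D$, consider the $p_D$ given pairs whose distance lies in $(D/2,D]$. Cut their geodesics into parts of length $r_0=D/b^{2\nu}$, and let $U_D$ be the set of endpoints of the parts. Then $|U_D|\le2p_Db^{2\nu}$, and so $\sum_D|U_D|\le N$.

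Take the union of the collections ${\cal T}(U_D,D/b^{2\nu})$ over all $D$ with $p_D>0$. By Claim \ref{cl:count}, its total size is at most $18\nu^2N$. The scales used for $D$ lie in $[D/N^2,2D]$, so each scale has $w=O(\nu^3\log N)$ tasks. By Theorem \ref{thm:tasks} and \eqref{eq:sizes}, all the tasks are fulfilled by a subgraph $H$ with
\[
\ex(H)\le N\cdot(\eps^{-1}\log p)^{O(1)}=p\cdot(\log p)^{O(\log(1/\eps))}~.
\]

Let $y,z$ be a given pair with $D/2<d(y,z)\le D$. Lemma \ref{lem:sites}, with $\hat y=y$ and $\hat z=z$, shows that
\[
d_H(y,z)\le(1+4108/b)\,d(y,z)\le(1+\eps/3)\,d(y,z)~.
\]
Finally, keep an edge of the original graph if its entire path belongs to $H$. Dropping the incomplete paths does not increase the excess and does not affect distances between original vertices. Under the original weights, the stretch is at most $(1+\eps/3)^2\le1+\eps$.
\end{proof}

\begin{remark}
For rational weights the construction takes deterministic polynomial time. If $N>p^2$, the exact shortest paths already meet the bound. Otherwise only polynomially many subdivision vertices are ever named, and each can be stored as a position on an original edge. Number the unit edges of each original edge consecutively. Then geodesics, their intersections and the tie-breaking rule can all be computed without writing out the subdivision.
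\end{remark}

The excess cannot be $O(p)$, even for constant $\eps$. This follows from a standard girth argument; see also \cite{NS24}.

\begin{claim}\label{cl:lb}
For infinitely many $p$ there are an unweighted graph and $p$ pairs, such that every subgraph with stretch less than 3 on these pairs has excess $\Omega(p\log p)$.
\end{claim}
\begin{proof}
Take a connected 4-regular graph with $n$ vertices and girth at least $4m$, where $m=\Theta(\log n)$ \cite{ES63}. Cut an Euler tour into $p=\lceil2n/m\rceil$ parts of length $m$, and take the endpoints of each part as a pair. Each part is a path, and any other path between its endpoints has length at least $3m$. So all $2n$ edges are needed, and the excess is $n+1=\Omega(p\log p)$.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Ultra-Sparse Near-Additive Spanners}

Lemma \ref{lem:sites} covers all geodesics that stay close to the sites, however many there are. Choosing the sites to be a net of the whole graph therefore gives a guarantee for all pairs.

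\begin{theorem}\label{thm:spanner}
Let $G$ be a connected unweighted graph with $n\ge4$ vertices, let $t\ge1$, and let $0<\eps\le1/2$. Then $G$ has a subgraph $H$ with at most $n-1+n/t$ edges such that, for all $x,y\in V$,
\[
d_H(x,y)\le(1+\eps)\,d_G(x,y)+t\cdot(\log n)^{O(\log(1/\eps))}
\qquad\text{and}\qquad
d_H(x,y)\le O(t\log n)\cdot d_G(x,y)~.
\]
\end{theorem}
\begin{proof}
We first find a connected spanning subgraph $H_1$, of excess at most $n/(2t)$, that satisfies the first inequality. If $\eps\le1/n$, the allowed additive term is at least $n$, and any spanning tree will do. So assume $\eps>1/n$.

Let $b$ be the least power of 2 that is at least $2^{12}/\eps$. Put $N=n$, and let $\nu=O(\log\log n)$ be the least integer with $\Delta_\nu>n$. Subdivide every edge into the same large power-of-two number of edges, but continue to measure lengths in the original units. By Claim \ref{cl:count} and Theorem \ref{thm:tasks}, there is a number $F=(\eps^{-1}\log n)^{O(1)}$, $F\ge1$, such that for every $U\subseteq V$ and $r_0\ge1$, the tasks ${\cal T}(U,r_0)$ are fulfilled by a subgraph of excess at most $F|U|$.

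Let $t'$ be the least power of 2 that is at least $2Ft$. If $n\le t'$, a spanning tree again suffices. Otherwise, let $U\subseteq V$ be a maximal set with pairwise distances greater than $2t'$. The balls of radius $t'$ around its vertices are disjoint, and each contains at least $t'$ original vertices. Hence $|U|\le n/t'$. Every vertex of the subdivided graph is within distance $r_0=4t'$ of $U$. Put $D=r_0b^{2\nu}$, and let $H_0$ fulfill ${\cal T}(U,r_0)$ with $\ex(H_0)\le n/(2t)$.

The paths between sites that Lemma \ref{lem:sites} provides have length at most $D+\eps D\le2D$. Delete from $H_0$ every edge that lies on no simple path of $H_0$ of length at most $2D$ between two sites. The conclusion of that lemma still holds. What remains consists of whole original edges, and every non-isolated vertex is within distance $D$ of a site in $H_0$. Obtain $H_1$ by adding a breadth-first forest of $G$, whose roots are the sites and the non-isolated vertices of $H_0$. This does not change the excess. In $H_1$, every vertex is within distance $r_0+D\le2D$ of a site.

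For two sites $y,z$, cut their geodesic into parts of length $D$, assign to each of its vertices a nearest site, and apply Lemma \ref{lem:sites} to each part. This gives $d_{H_1}(y,z)\le(1+\eps)d_G(y,z)+\eps D$. Hence for all $x,y\in V$,
\[
d_{H_1}(x,y)\le4D+(1+\eps)(d_G(x,y)+4D)+\eps D\le(1+\eps)d_G(x,y)+11D~,
\]
where $D=O(tFb^{2\nu})=t\cdot(\log n)^{O(\log(1/\eps))}$.

We now add at most $n/(2t)$ edges to get the second inequality. Put $t''=\lceil6t\rceil$. If $n\le t''$, nothing needs to be added. Otherwise, let $Z$ be a maximal set with pairwise distances greater than $2t''$ in $H_1$, so that $|Z|\le n/(6t)$. Assign every vertex to a member of $Z$ that is nearest in $H_1$. This forms $|Z|$ clusters, and two vertices of one cluster are at distance at most $4t''$ in $H_1$.

Call two clusters adjacent if an edge of $G$ joins them. The graph of clusters has a spanner with stretch $O(\log n)$ and at most $3|Z|$ edges \cite{ADD93}. For each edge of this spanner, add one corresponding edge of $G$ to $H_1$. The endpoints of every edge of $G$ are now at distance $O(t\log n)$.
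\end{proof}

Taking $t=\log n$ gives the following.

\begin{corollary}
For every constant $\eps>0$, every unweighted $n$-vertex graph has a $(1+\eps,\mathrm{polylog}\,n)$-spanner with $n+o(n)$ edges.
\end{corollary}

\subsection{Minors}

Theorem \ref{thm:main} turns any emulator for a set of terminals into a minor of nearly the same size.

\begin{theorem}\label{thm:minor}
Let $G$ be a connected weighted graph with terminal set $S$, and let $0<\eps\le1/2$. Let $J$ be a graph with $S\subseteq V(J)\subseteq V$ and at most $p$ edges, $p\ge4$, in which every edge $(x,y)$ has weight $d_G(x,y)$. Suppose that $d_J\le\alpha\cdot d_G$ on $S\times S$. Then $G$ has an $\alpha(1+\eps)$-approximating minor with at most $p\cdot(\log p)^{O(\log(1/\eps))}$ vertices and edges.
\end{theorem}
\begin{proof}
Apply Theorem \ref{thm:main} to the pairs that form the edges of $J$. The resulting connected subgraph $H$ satisfies $d_G\le d_H\le\alpha(1+\eps)d_G$ on $S\times S$. Repeat the following operations as long as one of them applies: delete a non-terminal of degree 1; replace a non-terminal of degree 2 and its two edges by one edge of the same total weight; delete a heaviest one of two parallel edges. The last operation is given priority, so no loops arise. These are minor operations. They preserve connectivity and terminal distances, and do not increase the excess.

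Let the final graph have $m$ vertices. It has at most $m-1+\ex(H)$ edges, and its non-terminals have degree at least 3. Thus $3(m-|S|)\le2(m-1+\ex(H))$, which gives $m\le3|S|+2\,\ex(H)$. Finally, $|S|\le p+1$, because $J$ connects the terminals.
\end{proof}

Every metric on $\sigma$ points has a $(2k-1)$-spanner with $O(\sigma^{1+1/k})$ edges \cite{ADD93}. We take $J$ to be such a spanner of the terminal metric.

\begin{corollary}\label{cor:minor}
For every connected weighted graph with $\sigma\ge4$ terminals, every integer $k\ge1$ and every $0<\eps\le1/2$, there is a $(2k-1)(1+\eps)$-approximating minor with at most
\[
\sigma^{1+1/k}\cdot(\log\sigma)^{O(\log(1/\eps))}
\]
vertices and edges.
\end{corollary}

For $k=1$ and constant $\eps$, this matches the $\Omega(\sigma^2)$ lower bound of \cite{CGH16} on the number of vertices, up to a polylogarithmic factor.

\begin{thebibliography}{BKMP10}

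\bibitem[AB17]{AB17}
A.~Abboud and G.~Bodwin. The 4/3 additive spanner exponent is tight. {\em J. ACM}, 64(4), 2017.

\bibitem[ABP18]{ABP18}
A.~Abboud, G.~Bodwin, and S.~Pettie. A hierarchy of lower bounds for sublinear additive spanners. {\em SIAM J. Comput.}, 47(6):2203--2236, 2018.

\bibitem[ADD$^+$93]{ADD93}
I.~Alth\"ofer, G.~Das, D.~Dobkin, D.~Joseph, and J.~Soares. On sparse spanners of weighted graphs. {\em Discrete Comput. Geom.}, 9:81--100, 1993.

\bibitem[AFG26]{AFG26}
J.~Aeri, S.~Forster, and M.~Grilnberger. A general reduction from near-additive emulators to near-exact hopsets. arXiv:2607.07190, 2026.

\bibitem[BCF$^+$23]{BCF23}
C.~Busch, D.~Q. Chen, A.~Filtser, D.~Hathcock, D.~E. Hershkowitz, and R.~Rajaraman. One tree to rule them all: Poly-logarithmic universal Steiner tree. In {\em FOCS}, 2023.

\bibitem[BEG$^+$22]{BEG22}
M.~Bezdrighin, M.~Elkin, M.~Ghaffari, C.~Grunau, B.~Haeupler, S.~Ilchi, and V.~Rozho\v{n}. Deterministic distributed sparse and ultra-sparse spanners and connectivity certificates. arXiv:2204.14086, 2022.

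\bibitem[BKMP10]{BKMP10}
S.~Baswana, T.~Kavitha, K.~Mehlhorn, and S.~Pettie. Additive spanners and $(\alpha,\beta)$-spanners. {\em ACM Trans. Algorithms}, 7(1), 2010.

\bibitem[CC25]{CC25}
H.-C. Chang and J.~Conroy. Distance approximating minors for planar and minor-free graphs. In {\em FOCS}, 2025.

\bibitem[CCTY26]{CCTY26}
Y.~Chen, Y.~Chen, Z.~Tan, and M.~Yang. Improved bounds on distance preservers. arXiv:2611.05878, 2026.

\bibitem[CE06]{CE06}
D.~Coppersmith and M.~Elkin. Sparse sourcewise and pairwise distance preservers. {\em SIAM J. Discrete Math.}, 20(2), 2006.

\bibitem[CGH16]{CGH16}
Y.~K. Cheung, G.~Goranci, and M.~Henzinger. Graph minors for preserving terminal distances approximately -- lower and upper bounds. In {\em ICALP}, 2016.

\bibitem[CGK13]{CGK13}
M.~Cygan, F.~Grandoni, and T.~Kavitha. On pairwise spanners. In {\em STACS}, 2013.

\bibitem[CKT22]{CKT22}
H.-C. Chang, R.~Krauthgamer, and Z.~Tan. Almost-linear $\varepsilon$-emulators for planar graphs. In {\em STOC}, 2022.

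\bibitem[CL26]{CL26}
S.~Chechik and G.~Lifshitz. $(\alpha,\beta)$ spanners and hybrid spanners with nearly tight bounds. arXiv:2609.39617, 2026.

\bibitem[EM21]{EM21}
M.~Elkin and S.~Matar. Ultra-sparse near-additive emulators. In {\em PODC}, 2021. arXiv:2106.01036.

\bibitem[EN19]{EN19}
M.~Elkin and O.~Neiman. Efficient algorithms for constructing very sparse spanners and emulators. {\em ACM Trans. Algorithms}, 15(1), 2019. arXiv:1607.08337.

\bibitem[EN20]{EN20}
M.~Elkin and O.~Neiman. Near-additive spanners and near-exact hopsets, a unified view. arXiv:2001.07477, 2020.

\bibitem[EP04]{EP04}
M.~Elkin and D.~Peleg. $(1+\eps,\beta)$-spanner constructions for general graphs. {\em SIAM J. Comput.}, 33(3):608--631, 2004.

\bibitem[ES23]{ES23}
M.~Elkin and I.~Shabat. Path-reporting distance oracles with logarithmic stretch and size $O(n\log\log n)$. In {\em FOCS}, 2023.

\bibitem[ES63]{ES63}
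P.~Erd\H{o}s and H.~Sachs. Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl. {\em Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe}, 12, 1963.

\bibitem[Fil19]{Fil19}
A.~Filtser. Steiner point removal with distortion $O(\log k)$ using the Relaxed-Voronoi algorithm. {\em SIAM J. Comput.}, 48(2),2019.

\bibitem[KNZ14]{KNZ14}
R.~Krauthgamer, H.~L. Nguyen, and T.~Zondiner. Preserving terminal distances using minors. {\em SIAM J. Discrete Math.}, 28(1), 2014.

\bibitem[KP22]{KP22}
S.~Kogan and M.~Parter. Having hope in hops: New spanners, preservers and lower bounds for hopsets. In {\em FOCS}, 2022. arXiv:2211.06920.

\bibitem[KS97]{KS97}
P.~N. Klein and S.~Subramanian. A randomized parallel algorithm for single-source shortest paths. {\em J. Algorithms}, 25(2), 1997.

\bibitem[NS24]{NS24}
O.~Neiman and I.~Shabat. On the size overhead of pairwise spanners. In {\em ITCS}, 2024.

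\bibitem[Pet09]{Pet09}
S.~Pettie. Low distortion spanners. {\em ACM Trans. Algorithms}, 6(1), 2009.

\bibitem[TZ06]{TZ06}
M.~Thorup and U.~Zwick. Spanners and emulators with sublinear distance errors. In {\em SODA}, pages 802--809, 2006.

\bibitem[TZ23]{TZ23}
Z.~Tan and T.~Zhang. Almost-optimal sublinear additive spanners. In {\em STOC}, 2023. arXiv:2303.12768.

\end{thebibliography}

\end{document}
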